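\documentclass[a4paper,11pt,leqno]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{enumerate,amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rmk}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\veps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\s}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\dd}{{\rm d}}
\newcommand{\jy}{\langle y\rangle}
\def\d{\partial}
\def\div{{\rm div}\,}
\allowdisplaybreaks

\begin{document}

\title{\textsc{\Large\textbf{Finite-time formation of density discontinuities for the 2-D non-homogeneous incompressible Euler equations with smooth forcing}}}
\author{Claude}
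\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}
{\footnotesize
The known singularities of the two-dimensional incompressible Euler equations with variable density are detected at the level of derivatives, such as the vorticity.
We prove that the density itself can break down.

For every smooth, positive, non-constant initial density and every smooth compactly supported initial velocity, we construct a force, $\mc C^\infty$ and compactly supported in space-time,
under which the density becomes discontinuous at the first singular time. The force acts in the momentum equation only.
The velocity stays continuous, while a continuum of fluid particles, carrying a whole interval of densities, collapses to one point.
The proof turns a thin density layer into a much thinner one with almost no loss of density contrast, and repeats this operation infinitely many times.
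}

\paragraph*{\small 2020 Mathematics Subject Classification:}{\footnotesize 35Q31 (primary); 35B44, 76B70 (secondary).}

\paragraph*{\small Keywords: }{\footnotesize incompressible Euler equations; variable density; front formation; collision of particles; finite-time singularities.}

\section{Introduction} \label{s:intro}

This paper is about singularities of the \emph{non-homogeneous incompressible Euler equations} in the plane,
\begin{equation} \label{eq:E}
\left\{\begin{array}{l}
\d_t\rho+u\cdot\nabla\rho=0 \\[1ex]
\rho\,\d_tu+\rho\,u\cdot\nabla u+\nabla\Pi=f \\[1ex]
\div u=0\,.
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the pressure $\Pi$, which depend on $(t,x)\in\R_+\times\R^2$. The external force $f$ will always be smooth.
We prescribe an initial datum without vacuum:
\begin{equation} \label{eq:datum}
(\rho,u)_{|t=0}=(\rho_0,u_0)\,,\qquad \div u_0=0\,,\qquad 0<\rho_*\leq\rho_0\leq\rho^*\,.
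\end{equation}

Our goal is to show that a smooth solution of \eqref{eq:E} can develop a \emph{discontinuity of the density} in finite time.
We first recall what is known and explain the question. The main theorem is stated in Subsection \ref{ss:results}.

\subsection{Review of regularity and blow-up results} \label{ss:previous}

When the density is constant, smooth data and smooth forces give rise to global smooth solutions \cite{Wol, Kato}.
With variable density, the equations are locally well-posed in Besov spaces embedded in $W^{1,\infty}$, see \cite{D1, DF}, and a solution can be continued
as long as $\nabla u\in L^1_t(L^\infty)$, see \cite{BLS}. For the unforced system at subcritical regularity, Fanelli \cite{F} proved that one directional derivative is enough: at a finite blow-up time $T$,
\begin{equation} \label{eq:crit}
\int_0^T\|\d_Xu(t)\|_{L^\infty}\,\dd t=+\infty\,,\qquad\mbox{ where }\quad X:=\nabla^\perp\rho\,,\quad \d_Xu:=X\cdot\nabla u\,.
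\end{equation}

Whether blow-up occurs at all was asked by Lions \cite{Lions}, and has recently been settled.
C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM2} obtained blow-up of the vorticity with sources of limited H\"older regularity in the mass and momentum equations.
Deng, Luo, Shao and Yin \cite{DLSY} then constructed smooth finite-energy solutions with $f=0$ whose vorticity becomes unbounded in finite time.
Related constructions concern the forced porous media and Boussinesq equations \cite{CM, CLM1, AB} and the unforced Euler equations in three dimensions
(see \cite{ABC}, and the exposition \cite{Zheng} of OpenAI's construction).

\subsection{Motivations: what can be lost at the blow-up time} \label{ss:motiv}

The results above concern derivatives of the solution. Now, the vector field $X$ solves
\begin{equation} \label{eq:X}
\d_tX+u\cdot\nabla X=\d_Xu\,,
\end{equation}
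so the quantity in \eqref{eq:crit} is the one which pushes the level lines of the density together. It is natural to ask how far this process can go.
Can two different level lines meet? In other words, can an ideal fluid create a density jump by itself?

This is a form of the classical problem of front formation, see \cite{HB, CMT}.
C\'ordoba and Fefferman \cite{CF} proved that two level lines cannot collapse uniformly along an arc if $u\in L^1_t(L^\infty)$, which leaves open a collapse at a point.
If the force is allowed to be merely H\"older continuous, one can prescribe a self-similar compression and read off the force, as in \cite{ACM, BDL}.
With smooth forces, the constructions \cite{CM, CLM1, AB} suggest amplifying a sequence of oscillations at smaller and smaller scales.
In those works, however, the amplitudes of the successive oscillations tend to zero. A discontinuity requires a density contrast of \emph{fixed} size to be carried through infinitely many scales.

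To the best of our knowledge, no example of loss of continuity of the density at the first singular time was known for \eqref{eq:E} with smooth data and a smooth (or zero) force.

\subsection{Main result} \label{ss:results}

\paragraph{Basic assumptions.} We make two hypotheses on the initial datum.
\begin{itemize}
\item[\bf (A1)] One has $\rho_0\in\mc C^\infty(\R^2)$ and $u_0\in\mc C^\infty_c(\R^2)$, and \eqref{eq:datum} holds.
\item[\bf (A2)] There is a smooth curve $\gamma:[0,1]\to\R^2$ with $(\rho_0\circ\gamma)'>0$. We set $\rho_-:=\rho_0(\gamma(0))$ and $\rho_+:=\rho_0(\gamma(1))$.
\end{itemize}
A curve as in \textbf{(A2)} exists as soon as $\rho_0$ is not constant. The ratio $\rho_+/\rho_-$ may be arbitrarily large, or arbitrarily close to $1$.

\paragraph{Statement of the main result.}

\begin{thm} \label{th:main}
Assume {\rm\textbf{(A1)}} and {\rm\textbf{(A2)}}, and let $T>0$. There exist a force
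\[
f\in\mc C^\infty_c\big([0,+\infty[\,\times\R^2\big)\,,
\]
a point $x_*\in\R^2$ and a smooth solution $(\rho,u,\Pi)$ of \eqref{eq:E}-\eqref{eq:datum} on $[0,T[\,\times\R^2$, with $u$ and $\Pi$ supported in a fixed compact set,
which have the following properties.
\begin{enumerate}[(i)]
\item The solution extends smoothly to $\big([0,T]\times\R^2\big)\setminus\{(T,x_*)\}$, and $u$ extends continuously to $[0,T]\times\R^2$.
\item The function $\rho(T,\cdot)$ takes every value of $[\rho_-,\rho_+]$ in every punctured neighbourhood of $x_*$. In particular, it does not agree almost everywhere with a continuous function.
\item Let $\Psi_t$ be the flow of $u$. There is a compact connected set $\mf C$, with $\rho_0(\mf C)\supset[\rho_-,\rho_+]$, such that
\[
\lim_{t\to T^-}\ \sup_{x\in\mf C}\,|\Psi_t(x)-x_*|=0\,.
\]
\end{enumerate}
\end{thm}

\begin{rmk} \label{r:homog}
The force is smooth through the time $T$, and the density is exactly transported. By \cite{Wol, Kato}, such a force cannot produce any singularity when $\rho_0$ is constant.
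Thus assumption \textbf{(A2)} is necessary.
\end{rmk}

\begin{rmk} \label{r:crit}
By (ii), $\|\nabla\rho(t)\|_{L^\infty}\to+\infty$, and \eqref{eq:crit} follows from \eqref{eq:X}. Property (iii) says more. Since distinct trajectories collide,
the velocity has no Osgood modulus of continuity with a constant which is integrable in time. In particular, it is not log-Lipschitz in that sense,
and $\int_0^T\|{\rm curl}\,u\|_{L^\infty}\,\dd t=+\infty$ (see Chapters 3 and 7 of \cite{BCD}).
\end{rmk}

\begin{rmk} \label{r:force}
If $u_0=0$, replacing $(u,f)$ by $\big(\lambda u(\lambda t,x),\lambda^2f(\lambda t,x)\big)$ makes the force as small as we like in any $\mc C^k$ norm, at the price of a later singular time.
We do \emph{not} prove that one can take $f=0$. In this respect Theorem \ref{th:main} does not contain the result of \cite{DLSY}; its novelty is the nature of the singularity.
\end{rmk}

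\subsection{Ideas of the proof} \label{ss:ideas}

We follow the general plan of C\'ordoba and Mart\'inez-Zoroa \cite{CM}, also used in \cite{CLM1, AB}: each scale amplifies a tiny seed at a much smaller scale, and the errors go into the force.
The step from one scale to the next is different, and rests on three observations.

First, thin layers respond strongly to small forces. Suppose that $1/\rho$ varies linearly across a flat layer of thickness $h$.
A spatially uniform tangential force of size $h$ then shears the layer by an amount of order $1$ in unit time. Hence we can prescribe the shear $m(t)$ at a very small cost.

Second, in a thin jet along a material curve which crosses the layer, fluid particles slide like beads on a wire. This is the Lagrangian description of boundary layers of van Dommelen and Shen \cite{vDS}.
In our situation, the displacement $\xi$ of a bead along a straight wire solves
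\begin{equation} \label{eq:L0}
\mc L_0\xi:=\big((1+m^2)\,\xi'\big)'+m\,m''\,\xi=0\,.
\end{equation}
This equation is \emph{linear even for displacements comparable with the width of the layer}. An oscillating $m$ launches the beads from exponentially small seeds.
We then let them fly freely, and stop them with a last change of $m$. Beads coming from almost the whole layer end up side by side, and form a new layer with almost the same density contrast.

Third, the new layer must be nearly free of shear, or it could not be used again. All these beads must therefore stop simultaneously, with a precision much finer than our knowledge of the old layer.
We achieve this by bending the wire. Its shape solves a functional equation whose linearisation can be inverted explicitly, to leading order.

It remains to correct the jet by an expansion in its thickness. No stability estimate for the Euler equations is needed.

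\subsection*{Organisation of the paper}
Section \ref{s:tools} contains elementary facts on area-preserving maps and the study of \eqref{eq:L0}.
In Section \ref{s:layers} we state the inductive step and deduce Theorem \ref{th:main} from it. The inductive step is proved in Section \ref{s:step}.

\subsection*{Notation}
We set $\nabla^\perp=(-\d_2,\d_1)$ and $\jy=(1+y^2)^{1/2}$. Norms in $\mc C^k$ involve both time and space derivatives.
In $\Psi_t$, the subscript indicates the value of time; otherwise, a variable in subscript denotes a partial derivative.
A cut-off is a smooth function with values in $[0,1]$.

\section{Tools} \label{s:tools}

\subsection{Motions and generating functions} \label{ss:motions}

A \emph{motion} on $[0,S]$ is a smooth family $(\Psi_t)$ of area-preserving diffeomorphisms of $\R^2$, equal to the identity outside a fixed compact set, with $\Psi_0=\Id$. We associate with it
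\[
\rho:=\rho_0\circ\Psi_t^{-1}\,,\qquad u[\Psi]:=(\d_t\Psi_t)\circ\Psi_t^{-1}\,,\qquad G[\Psi]:=(\rho_0\,\d_t^2\Psi_t)\circ\Psi_t^{-1}\,.
\]
For any smooth $\Pi$, the triple $(\rho,u[\Psi],\Pi)$ solves \eqref{eq:E} with $f=G[\Psi]+\nabla\Pi$.

We will localise and regularise area-preserving maps through their generating functions.
Consider a diffeomorphism $(x_1,x_2)\mapsto(y_1,y_2)$ for which $(x_1,y_2)$ can be used as coordinates on a rectangle.
It has Jacobian $1$ if and only if the form $(x_2-y_2)\,\dd x_1+(y_1-x_1)\,\dd y_2$ is closed, that is, if and only if
\begin{equation} \label{eq:gen}
y_1=x_1+\d_{y_2}\psi(x_1,y_2)\,,\qquad x_2=y_2+\d_{x_1}\psi(x_1,y_2)
\end{equation}
for some function $\psi$. Conversely, any $\psi$ with $1+\d_{x_1}\d_{y_2}\psi>0$ defines such a map.

\subsection{The choice of the shear} \label{ss:shear}

\begin{lemma} \label{l:m}
Let $\de>0$ be small and $K:=2/\de$. There exist smooth functions $m:\R\to\R$ and $\Xi:[-K,+\infty[\,\to\,]0,1]$, with $\mc L_0\Xi=0$, and a time $t_1=1/\de+O(1)$,
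such that the following holds, with constants independent of $\de$.
\begin{enumerate}[(i)]
\item For $t\leq-K-1$, $m=0$. For $t\geq0$, $m''=0$ and $\Xi=1$.
\item For $t\leq1$, the functions $m$ and $\Xi'/\Xi$ are bounded together with all their derivatives, and $\Xi(t')\leq C\,\Xi(t)$ for $t'\leq t$.
\item On $[-K,-t_1]$, one has $\Xi(t)\leq C\de\,e^{c(t+t_1)}$, with $c>0$.
\item On $[-t_1,-1]$, $m=2$ and $\Xi$ is affine, with slope $\de+O(\de^2)$.
\item On $[-1,0]$, $m-2$ and $\Xi-1$ are $O(\de)$ in $\mc C^2$, and $m'(0)=\frac52\de+O(\de^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The substitution $\zeta=\sqrt{1+m^2}\,\xi$ turns \eqref{eq:L0} into
\begin{equation} \label{eq:zeta}
\zeta''=\left(\frac{m'}{1+m^2}\right)^{2}\zeta\,.
\end{equation}
Start with a fixed smooth $m$, equal to $\sin t$ for $t\leq-1$ and to $2$ for $t\geq0$.
In the periodic region, the coefficient in \eqref{eq:zeta} is non-negative and not identically zero. The monodromy matrix thus has positive entries and determinant $1$,
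so it has an eigenvalue larger than $1$ with a positive eigenvector.
We obtain a solution with $\zeta>0$ and $\zeta'>0$ on $\R$, which for $t\leq-1$ is the product of a periodic function and $e^{ct}$, with $c>0$.

For $t\geq0$ this solution is affine, so $\zeta'/\zeta=\de$ at a time $1/\de+O(1)$. Translate time so that this happens at $t=-1$, and call $-t_1$ the new position of the old origin.
Let $\Xi$ be the multiple of $\zeta/\sqrt{1+m^2}$ with $\Xi(-1)=1$. Then $\Xi'(-1)=\de$ and $\Xi(-t_1)=O(\de)$.

Next, modify $m$ for $t\geq-1$ by imposing $m''=A\,\de\,\theta$, where $A\in[2,3]$ and $\theta\in\mc C^\infty_c(]-1,0[)$ is a fixed non-negative function with integral $1$. Continue $\Xi$ as a solution of $\mc L_0\Xi=0$.
On $[-1,0]$, both $m-2$ and $\Xi-1$ are $O(\de)$ in $\mc C^2$, and
\[
\big((1+m^2)\,\Xi'\big)(0)=5\de-2A\de+O(\de^2)\,.
\]
By continuity, $\Xi'(0)=0$ for some $A=5/2+O(\de)$. Then $\Xi$ is constant for $t\geq0$. It is non-decreasing on $[-1,0]$, because $(1+m^2)\Xi'$ is non-increasing there.
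Finally, divide $\Xi$ by $\Xi(0)=1+O(\de)$ and cut $m$ off on $[-K-1,-K]$.
The function $\Xi'/\Xi$ is bounded by construction, and its derivatives are bounded because it solves a Riccati equation.
\end{proof}

From now on, $K$, $m$ and $\Xi$ are attached to $\de$ by this lemma. We set
\[
\mc L\vphi:=\Xi^{-1}\mc L_0(\Xi\vphi)=\Xi^{-2}\big((1+m^2)\,\Xi^2\vphi'\big)'\,.
\]
Although $\Xi$ grows by an exponentially large factor, $\mc L$ can be inverted with only a polynomial loss.

\begin{lemma} \label{l:green}
Let $0<t_2\leq1$, $Q\geq1$ and $j\geq0$, and set $\|g\|:=\sum_{i\leq j}\sup_{[-K,t_2]}|(Q^{-1}\d_t)^ig|$.
If $\|c_i\|\leq\de^3$ and $\de$ is small, depending on $j$, then the problem
\[
\mc L\vphi+c_0\vphi+c_1\vphi'+c_2\vphi''=g\,,\qquad \vphi'(-K)=0\,,\quad\vphi(0)=0
\]
has a unique solution, and $\|\vphi\|+\|\vphi'\|+\|\vphi''\|\leq C_j\,\de^{-2}\|g\|$. If $g=0$ for $t\leq0$, then $\vphi=0$ for $t\leq0$.
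\end{lemma}

\begin{proof}
When the $c_i$ vanish, the solution is determined by $\vphi(0)=0$ and
\begin{equation} \label{eq:green}
\vphi'(t)=\frac{1}{(1+m^2)\,\Xi^2}\int_{-K}^t\Xi^2g\,.
\end{equation}
By Lemma \ref{l:m}(ii), $|\vphi'|\leq CK\sup|g|$ and $|\vphi|\leq CK^2\sup|g|$. Higher derivatives are read from the equation.
The general case follows from a Neumann series, each term of which vanishes for $t\leq0$ if $g$ does.
\end{proof}

The same proof applies when $g$ and the $c_i$ depend on parameters and the norm includes derivatives with respect to them.

\section{Thin layers and proof of Theorem \ref{th:main}} \label{s:layers}

Write $[1/\rho_+,1/\rho_-]=[b_*-\underline a,b_*+\underline a]$ and set
\[
b(\beta):=b_*+\beta\,.
\]
After reparametrising $\gamma$ and extending it a little, we have $1/\rho_0(\gamma(\beta))=b(\beta)$ in a neighbourhood of $[-\overline a,\overline a]$, for some $\overline a\in\,]\underline a,b_*[\,$.
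All constants below may depend on $b_*$, $\underline a$ and $\overline a$.

\subsection{The inductive step} \label{ss:statement}

Our model for a layer is the shear flow
\[
M(t,\alpha,\beta):=\big(\alpha+m(t)\,b(\beta)\,,\ \beta\big)\,,
\]
in which the particle $(\alpha,\beta)$ has density $1/b(\beta)$. We use it with length unit $h$ and time unit
\[
\tau:=\de^{20}\,.
\]

\begin{defin} \label{d:layer}
Let $S>(K+2)\tau$ and $P_a:=[-1,1]\times[-a,a]$. A motion $\Psi$ on $[0,S+\tau]$ \emph{carries a $(\de,h,a,r)$-layer at time $S$} if there are a smooth embedding $\mf e:P_a\to\R^2$,
a point $x_0$, a vector $V$ with $|V|\leq1-\de$ and an orthogonal matrix $\mathsf R$ such that:
\begin{itemize}
\item $|\det D\mf e|=h^2$ and $\rho_0(\mf e(\alpha,\beta))=1/b(\beta)$;
\item the map $Y$ defined on $[-K-2,1]\times P_a$ by
\begin{equation} \label{eq:frame}
\Psi_{S+\tau t}\big(\mf e(\alpha,\beta)\big)=x_0+\tau t\,V+h\,\mathsf R\,Y(t,\alpha,\beta)
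\end{equation}
satisfies $\|Y-M\|_{\mc C^r}\leq\de^{10}$ and $Y(t,0,0)=M(t,0,0)$.
\end{itemize}
We call $\mf e(P_a)$ the \emph{patch} of the layer.
\end{defin}

In particular, the central particle has exactly zero acceleration for $t\geq0$.
In the next statement, a subscript $+$ marks the objects attached to $\de_+$.

\begin{prop} \label{p:step}
Let $k\geq1$ and $N_k:=200k+500$. There is an integer $r(k)$ and, for each $r\geq r(k)$, a number $\de(k,r)>0$, with the following property.
Assume that $\Psi$ carries a $(\de,h,a,r)$-layer at time $S$, with patch $\mc P$, and that
\[
\de\leq\de(k,r)\,,\qquad \de^{N_k}\leq h\leq\de^{30}\,,\qquad \underline a\leq a\leq\overline a\,.
\]
Define
\[
\de_+:=h^{k+2}\,,\qquad h_+:=\de_+^{N_k}\,,\qquad a_+:=a-\frac{8}{|\log\de|}\,,\qquad S_+:=S+(K_++2)\,\tau_+\,.
\]
Then there are a motion $\Psi^+$ on $[0,S_++\tau_+]\subset[0,S+\tau]$ and a smooth function $q$ such that:
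\begin{enumerate}[(a)]
\item $\Psi^+$ carries a $(\de_+,h_+,a_+,r+1)$-layer at time $S_+$, whose patch lies in the interior of $\mc P$;
\item $\Psi^+_t=\Psi_t$ and $q(t)=0$ for $t\leq S-(K+2)\tau$; at all times, $\Psi^+_t=\Psi_t$ outside a fixed compact subset of the interior of $\mc P$, and $q(t)$ is supported in $\Psi_t(\mc P)$;
\item $\big\|G[\Psi^+]-G[\Psi]+\nabla q\big\|_{\mc C^k}+\big\|u[\Psi^+]-u[\Psi]\big\|_{L^\infty}\leq\de$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{th:main}} \label{ss:proof-main}

We take Proposition \ref{p:step} for granted.

\paragraph*{The parameters.}
Call \emph{successor} of a pair $(k,r)$, with $r\geq r(k)$, the pair $(k+1,r)$ if $r\geq r(k+1)$, and the pair $(k,r+1)$ otherwise.
Start from $(k_0,r_0)=(1,r(1))$, a small $\de_0\leq\de(k_0,r_0)$, $h_0=\de_0^{30}$ and $a^{(0)}=\overline a$.
Given the parameters of rank $j$, define $\de_{j+1}$, $h_{j+1}$ and $a^{(j+1)}$ by the formulas of Proposition \ref{p:step}.
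Take for $(k_{j+1},r_{j+1})$ the successor of $(k_j,r_j)$ if $\de_{j+1}$ is below the threshold of that successor, and $(k_j,r_j)$ otherwise.

Since $\de_{j+1}\leq\de_j^{90}$, every pair is eventually left, so $k_j\to+\infty$.
If $\de_0$ is small, then $\sum_j8/|\log\de_j|\leq\overline a-\underline a$, hence $a^{(j)}\geq\underline a$ for all $j$.
As $N_k$ is increasing, all the numerical hypotheses of the proposition hold at each rank. Finally, we set
\[
S_j:=T-\sum_{i>j}(K_i+2)\,\tau_i\qquad(j\geq-1)\,.
\]
These times increase to $T$, and $S_{-1}>T/2$ if $\de_0$ is small.

\paragraph*{The first layer.}
Let $\mf e_0(\alpha,\beta)$ be the image of $\gamma(\beta)$ under the flow of $\nabla^\perp(1/\rho_0)$ at time $h_0^2\alpha$.
For small $h_0$, this is an embedding of a slightly enlarged rectangle $P_{\overline a}$. It satisfies $\rho_0\circ\mf e_0=1/b(\beta)$ and $\det D\mf e_0=-h_0^2$. Fix a reflection $\mathsf R$.

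On $[0,T/4]$, let $\Psi^0$ be the flow of $\chi(t)u_0$, where the cut-off $\chi$ equals $1$ near $0$ and vanishes near $T/4$.
Any embedding $F$ of the rectangle with Jacobian $-h_0^2$ can be joined to $h_0\mathsf R$ through such embeddings: use a translation, the family $\lambda^{-1}\big(F(\lambda\,\cdot)-F(0)\big)$ for $\lambda\in[0,1]$, and the connectedness of ${\rm SL}_2(\R)$.
We move the patch along such a path during $[T/4,T/2]$, starting from $F=\Psi^0_{T/4}\circ\mf e_0$ and keeping it at rest near both ends of this interval.
Afterwards, we move it according to $h_0\mathsf R\,M\big((t-S_0)/\tau_0,\cdot\big)$.

The velocity of the moving rectangle is divergence-free, so it has a stream function there. Cutting this function off outside the patch, we get a motion $\Psi^0$ with initial velocity $u_0$,
which carries a $(\de_0,h_0,\overline a,r_0)$-layer at time $S_0$, with $Y=M$.

\paragraph*{Passing to the limit.}
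Proposition \ref{p:step} now gives motions $\Psi^j$, all defined on $[0,T]$, functions $q_j$ and nested patches $\mc P_j=\mf e_j(P_{a^{(j)}})$.
By (b), the $j$-th modification does not affect times $t\leq S_{j-1}$. Hence $\Psi:=\lim\Psi^j$ and $\Pi:=\sum_jq_j$ are smooth for $t<T$, and they define a solution of \eqref{eq:E}-\eqref{eq:datum} with
\[
f:=G[\Psi^0]+\sum_{j\geq0}\big(G[\Psi^{j+1}]-G[\Psi^j]+\nabla q_j\big)\,.
\]
By (c), and because $k_j\to+\infty$, this series converges in $\mc C^k([0,T]\times\R^2)$ for every $k$. Its terms are supported in a fixed compact set.
So $f$ extends to a smooth compactly supported function on $[0,+\infty[\,\times\R^2$, by \cite{Seeley}. Again by (c), the velocities converge uniformly on $[0,T]\times\R^2$.

By (b), $\Psi^i_t(\mc P_j)=\Psi^j_t(\mc P_j)$ for $i\geq j$. By \eqref{eq:frame}, the union of these sets over $t\in[S_{j-1},T]$ has diameter at most $C(h_j+K_j\tau_j)$, which tends to $0$.
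Therefore the nested compact sets $\Psi^j_T(\mc P_j)$ shrink to a point $x_*$, and the supports of the successive modifications shrink to $(T,x_*)$. This proves (i).

For $|\beta|\leq\underline a$, the points $\Psi^j_T(\mf e_j(1,\beta))$ tend to $x_*$. They lie on the boundary of $\Psi^j_T(\mc P_j)$, so they differ from $x_*$ and are not affected by the later modifications.
The density at these points is $1/b(\beta)$, whence (ii).
Lastly, $\mf C:=\bigcap_j\mc P_j$ is compact and connected, and it meets each level set $\{\rho_0=1/b(\beta)\}$ with $|\beta|\leq\underline a$. This gives (iii). \qed

\section{Proof of Proposition \ref{p:step}} \label{s:step}

Throughout this section, $\de$ is small in terms of $k$ and $r$. We work in the rescaled time and space variables of \eqref{eq:frame}.
In the original variables, a force is multiplied by $h\tau^{-2}\leq h^{-1}$, and each derivative costs at most $C/h$. Thus
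\begin{equation} \label{eq:units}
\mbox{the $\mc C^k$ norm of a force is multiplied by at most $Ch^{-k-1}$.}
\end{equation}

We set
\[
\eta:=\frac1{|\log\de|}\,,\qquad a_i:=a-i\eta\,,\qquad Q:=\frac{\tau}{\tau_+}\,,\qquad \Delta:=\frac{K_++3}{Q}\,.
\]
The new layer will live on the rescaled time interval $[0,\Delta]$. Its relative thickness will be a number $\veps\in[2h_+/h,3h_+/h]$, fixed in Subsection \ref{ss:jet}.
From $\de_+=h^{k+2}\leq\de^{90}$ and the value of $N_k$, we get
\begin{equation} \label{eq:param}
\de^{-2}\leq Q\leq\de_+^{-20}\,,\qquad \de^{-2}\Delta+Q\Delta^2\leq\de_+^{17}\,,\qquad \veps\,Q^{10k+23}\leq\de_+^{38}\,h^{k+1}\,.
\end{equation}
Moreover, $\veps\geq\de^{(k+2)N_k^2}$.

\paragraph*{Counting derivatives.}
All the functions below are $\mc C^\infty$, but we estimate only finitely many derivatives.
From Subsection \ref{ss:beads} on, $g=O(\lambda)$ means that $g$ and its derivatives up to a certain order are bounded by $C|\log\de|^C\lambda$, with $C=C(k,r)$.
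This order is $r+1+L$ at the beginning, and each operation lowers it by an absolute constant. The number of operations depends only on $k$.
We let $L=L(k)$ be the total loss, increased by $k+3$. Then at least $r+1$ derivatives, and at least $k+3$, are always controlled. It is important that $L$ does not depend on $r$.

\subsection{Regularising the old layer} \label{ss:smooth}

We first recover the missing derivatives by a smoothing, in the spirit of Nash \cite{Nash}.
Let $Y_1$ and $Y_2$ be two families of area-preserving embeddings of $P_a$, which agree near $\d P_a$, are $\mc C^1$-close to $M$ and are bounded in $\mc C^{k+3}$.
By the chain rule, the forces $G_i=(b^{-1}\d_t^2Y_i)\circ Y_i^{-1}$ satisfy
\begin{equation} \label{eq:G-lip}
\|G_1-G_2\|_{\mc C^k}\leq C\,\|Y_1-Y_2\|_{\mc C^{k+2}}\,.
\end{equation}

The map $M(t)^{-1}\circ Y(t)$ preserves area, fixes the origin and is $C\de^{10}$-close to the identity in $\mc C^r$.
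On $P_{a-\eta/8}$, it has a generating function $\psi$ as in \eqref{eq:gen}, with $\|\psi\|_{\mc C^r}\leq C\de^{10}$, which vanishes at the origin together with its gradient.
Convolve $\psi$ in time and space, at scale $\lambda:=\de^{1/(L+3)}$, with a compactly supported kernel of integral $1$ whose moments of orders $1,\dots,r$ vanish.
Then subtract, for each $t$, the affine Taylor polynomial at the origin. The resulting function $\psi^\lambda$ satisfies
\[
\|\psi^\lambda-\psi\|_{\mc C^{k+4}}\leq C\lambda^{r-k-5}\leq Ch^{k+3}\,,\qquad \|\psi^\lambda\|_{\mc C^{r+L+2}}\leq C\de^{10}\lambda^{-L-3}=C\de^9\,,
\]
provided that
\[
r\geq r(k):=k+5+(L+3)(k+3)N_k\,.
\]
We replace $\psi$ by $\psi+\chi\,(\psi^\lambda-\psi)$. Here the cut-off $\chi$ equals $1$ on $[-K,\frac12]\times[-\frac34,\frac34]\times[-a_{1/2},a_{1/2}]$ and is supported in $[-K-1,\frac34]\times[-\frac78,\frac78]\times[-a_{1/4},a_{1/4}]$.

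This modification of the motion complies with (b). By \eqref{eq:units} and \eqref{eq:G-lip}, it contributes at most $h$ to the left-hand side of (c).
We may therefore assume that
\begin{equation} \label{eq:Y-M}
Y-M=O(\de^9)\qquad\mbox{ on }\quad[-K,\tfrac12]\times[-\tfrac12,\tfrac12]\times[-a_1,a_1]\,,
\end{equation}
and we still have $Y(t,0,0)=M(t,0,0)$.

\subsection{Beads on a material curve} \label{ss:beads}

Let $w=O(\de^6)$ be a function on $[-a_1,a_1]$ with $w(0)=0$. Our wire is the material curve
\[
\Gamma(t,\s):=Y\big(t,w(\s),\s\big)\,.
\]
Consider a bead of density $1/b(s)$, located at $\Gamma(t,\s(t))$. We require that it feel the same tangential force per unit volume as the fluid which it replaces. This reads
\begin{equation} \label{eq:bead}
\mc B(\s):=\Big(\frac{\dd^2}{\dd t^2}\big[\Gamma(t,\s)\big]-\frac{b(s)}{b(\s)}\,\Gamma_{tt}(t,\s)\Big)\cdot\Gamma_\s(t,\s)=0\,.
\end{equation}
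In terms of the displacement $\xi:=\s-s$, we have
\begin{equation} \label{eq:bead2}
\mc B(\s)=|\Gamma_\s|^2\xi_{tt}+2\,\Gamma_{t\s}\cdot\Gamma_\s\,\xi_t+\Gamma_{\s\s}\cdot\Gamma_\s\,\xi_t^2+\frac{\Gamma_{tt}\cdot\Gamma_\s}{b(\s)}\,\xi\,.
\end{equation}
In the model case $Y=M$, formula \eqref{eq:bead} gives
\begin{equation} \label{eq:bead-model}
\mc B(\s)=\big(m\xi+w(\s)\big)_{tt}\,\big(m+w'(\s)\big)+\xi_{tt}\,,
\end{equation}
which equals $\mc L_0\xi$ when $w=0$. Hence, in general,
\begin{equation} \label{eq:bead3}
\mc B(\s)=\mc L_0\xi+e_0\,\xi+e_1\,\xi_t+e_2\,\xi_{tt}+e_3\,\xi_t^2\,,\qquad e_i=e_i(t,\s)=O(\de^6)\,.
\end{equation}
If $w=0$, then $e_i=O(\de^9)$.

Let $|s|\leq a_2$ and $|s+p|\leq a_2$. We look for a solution on $[-K,\frac12]$ in the form
\[
\s=s+\Xi\,\vphi\,,\qquad \vphi_t(-K)=0\,,\quad\vphi(0)=p\,.
\]
Divided by $\Xi$, the equation becomes $\mc L\vphi=\mc N(t,s,\vphi,\vphi_t,\vphi_{tt})$, with $\mc N=O(\de^6)$. By Lemma \ref{l:green}, we can solve it by contraction in a ball of radius $\de^3$ around the constant $p$ in $\mc C^2$.
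In that ball, $\s$ stays in $[-a_1,a_1]$ because $0<\Xi\leq1$. The solution is smooth by the implicit function theorem.
Differentiating the equation and using Lemma \ref{l:green} again, we obtain
\begin{equation} \label{eq:phi}
\vphi(t;s,p)=p+O(\de^4)\,,\qquad\qquad\vphi(t;s,0)=0\,.
\end{equation}
If $w=0$, the error is $O(\de^7)$.

\subsection{Stopping all the beads at once} \label{ss:tuning}

The choice $p=-s$ brings the bead with label $s$ to the point $\s=0$ at time $0$. Since $\Xi(0)=1$ and $\Xi'(0)=0$, it arrives there with velocity
\[
v[w](s):=\vphi_t(0;s,-s)\,,\qquad|s|\leq a_2\,.
\]
Notice that $v[w](0)=0$. The next lemma is the key point of the construction.

\begin{lemma} \label{l:tuning}
There exists $w=O(\de^6)$, with $w(0)=0$, such that $v[w]=O(h_+/h)$.
\end{lemma}

\begin{proof}
Let $g=O(\lambda)$, with $g(0)=0$. We claim that the derivative of $v$ in the direction $g$, at any $w=O(\de^6)$, satisfies
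\begin{equation} \label{eq:dv}
v'[w]\,g=\frac{\de}{10}\,\big(s\,g'(0)-4\,g(s)\big)+O(\de^2\lambda)\,.
\end{equation}

Let $\dot\vphi$ be the corresponding derivative of $\vphi(t;s,-s)$. It satisfies the boundary conditions of Lemma \ref{l:green} and an equation of the form considered there,
with $c_i=O(\de^6)$ and right-hand side $-\Xi^{-1}(\d_w\mc B)\,g$.
By \eqref{eq:bead2}, this right-hand side is a linear combination of $g(\s)$, $g'(\s)$ and $g''(\s)$, with $O(1)$ coefficients. So $\dot\vphi=O(\de^{-2}\lambda)$.
By \eqref{eq:Y-M} and \eqref{eq:phi}, evaluating the right-hand side at $Y=M$, $w=0$ and $\vphi=-s$ changes it by $O(\de^4\lambda)$. Using \eqref{eq:bead-model}, we find
\[
\mc L\dot\vphi=-\,\Xi^{-1}\Big(m\,\big(g(\bar\s)\big)_{tt}-s\,(m\Xi)''\,g'(\bar\s)\Big)+O(\de^4\lambda)\,,\qquad\bar\s:=s\,(1-\Xi)\,.
\]
We insert this into \eqref{eq:green} and integrate the first term by parts. The boundary term vanishes at $t=0$ and is exponentially small at $t=-K$. Thus
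\[
\big(1+m(0)^2\big)\,\dot\vphi_t(0)=s\int_{-K}^0\kappa\;g'(\bar\s)\,\dd t+O(\de^3\lambda)\,,\qquad \kappa:=\Xi\,(m\Xi)''-(m\Xi)'\,\Xi'\,.
\]
We split the integral according to Lemma \ref{l:m}.
\begin{itemize}
\item On $[-K,-t_1]$, we have $|\kappa|\leq C\,\Xi^2$. The contribution is $O(\de^2\lambda)$.
\item On $[-t_1,-1]$, we have $\kappa=-2(\Xi')^2$, where $\Xi'=\de+O(\de^2)$ is constant, and $\Xi$ goes from $O(\de)$ to $1+O(\de)$. The contribution is $-2\de\,g(s)+O(\de^2\lambda)$.
\item On $[-1,0]$, we have $\kappa=(m\Xi)''+O(\de^2)$, $|\kappa|\leq C\de$ and $\bar\s=O(\de)$. Moreover, $(m\Xi)'(0)-(m\Xi)'(-1)=\frac52\de-2\de+O(\de^2)$. The contribution is $\frac12\de\,s\,g'(0)+O(\de^2\lambda)$.
\end{itemize}
As $1+m(0)^2=5+O(\de)$, this proves \eqref{eq:dv}.

Now start from $w_0=0$, for which $v[w_0]=O(\de^7)$. Given $w_j$ and $v_j:=v[w_j]$, set
\[
g_j(s):=\frac5{2\de}\,\Big(v_j(s)+\frac s3\,v_j'(0)\Big)\,,\qquad\mbox{ so that }\qquad\frac\de{10}\,\big(s\,g_j'(0)-4g_j\big)=-v_j\,.
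\]
Extend $g_j$ to $[-a_1,a_1]$ by the linear extension operator of \cite{Seeley}, and let $w_{j+1}:=w_j+g_j$.
By \eqref{eq:dv} and induction, $v_j=O(\de^{7+j})$ and $g_j=O(\de^{6+j})$. It is enough to stop at $j=(k+2)N_k^2$.
\end{proof}

We fix this $w$ from now on. For $t\geq0$, we have $\Gamma_{tt}(t,0)=M_{tt}(t,0,0)=0$. Hence $\s\equiv0$ solves \eqref{eq:bead} for $t\geq0$, \emph{whatever the value of $s$}.
Lemma \ref{l:tuning} and the Gr\"onwall lemma then give
\begin{equation} \label{eq:stopped}
s+\vphi(t;s,-s)=O(\veps)\qquad\mbox{ for }\quad0\leq t\leq\tfrac12\,,\quad|s|\leq a_2\,.
\end{equation}

\subsection{The jet at leading order} \label{ss:jet}

Near the wire, we use the labels $(s,n)$ defined by $(\alpha,\beta)=(w(s)+n,s)$, and we set
\[
Z(t,s,n):=Y\big(t,w(s)+n,s\big)\,.
\]
The particle $(s,n)$ has density $1/b(s)$, and $|\det DZ|=1$. So there are an orthonormal basis $(A_1,A_2)$ and numbers $\ell\in[2,3]$ and $c_*=O(1)$ such that
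\begin{equation} \label{eq:basis}
Z_s(0,0,0)=\ell\,A_1\,,\qquad Z_n(0,0,0)=c_*A_1+\ell^{-1}A_2\,.
\end{equation}
We fix $\veps:=\ell\,h_+/h$, and we restrict time to $t\leq\Delta$.

\paragraph*{The shaking which drives the next layer.}
Let
\[
t_+:=Qt-K_+-2\,,\qquad D(t):=\ell^{-1}\,b_*\,m_+(t_+)\,A_1\,.
\]
Then $D=0$ for $t\leq0$, and $|D^{(j)}|\leq C_jQ^j$. For each $t$, take the linear stream function of the constant field $\veps D(t)$, and multiply it by a cut-off supported in the image of $\{|\alpha|<\frac12,\,|\beta|<a_1\}$.
We compose $Y(t)$ with the time-one map of the resulting field. The cut-off can be chosen so that the new motion is exactly $Y+\veps D$ for $|\alpha|\leq\frac14$ and $|\beta|\leq a_2$.
By \eqref{eq:G-lip}, this changes the force by at most $\veps Q^{k+3}$ in $\mc C^k$. We call the result the \emph{background}.

\paragraph*{The final positions of the beads.}
We write $n=\veps y$, and choose three cut-offs whose derivatives are bounded by powers of $1/\eta$:
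\begin{itemize}
\item $\omega$ is supported in $]-a_3,a_3[\,$, equals $1$ on $[-\eta,a_4]$, and satisfies $-C/\eta\leq\omega'\leq1/a_5$;
\item $\chi_1$ is supported in $[-a_6,a_6]$ and equals $1$ on $[-a_7,a_7]$;
\item $\chi_2$ vanishes on $]-\infty,-\eta^2]$ and equals $1$ on $[\eta^2,+\infty[\,$.
\end{itemize}
Define
\[
p(s,y):=-\,y\,\chi_1(y)\,\Big(\chi_2(y)\,\omega(s)+\big(1-\chi_2(y)\big)\,\omega(-s)\Big)\,.
\]
This function vanishes for $y=0$, for $|y|\geq a_6$ and for $|s|\geq a_3$, and
\begin{equation} \label{eq:p}
p(s,y)=-y\qquad\mbox{ if }\quad|y|\leq a_7\quad\mbox{ and }\quad|s-y|\leq\eta/2\,.
\end{equation}
If $|y|\geq\eta^2$, then $p_s\geq-a_6/a_5$; otherwise $|p_s|\leq C\eta$. In both cases, $1+p_s\geq\eta/\overline a$. In particular, $s\mapsto s+p(s,y)$ maps $[-a_2,a_2]$ onto itself.
The leading-order jet is
\[
\s^0(t,s,y):=s+\Xi(t)\,\vphi\big(t;s,p(s,y)\big)\,.
\]
By \eqref{eq:phi} and $0<\Xi\leq1$, it satisfies
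\begin{equation} \label{eq:sigma0}
\mc B(\s^0)=0\,,\qquad\s^0-s=O(\Xi)\,,\qquad\s^0_s\geq\frac{\eta}{2\overline a}\,.
\end{equation}
The last inequality says that the beads on a given line never overtake one another.

\subsection{Correcting the jet} \label{ss:correct}

We work on the region
\[
-K\leq t\leq\Delta\,,\qquad|s|\leq a_2\,,\qquad|\veps y|\leq n_0:=Q^{-10}\,,
\]
and we set $\mu:=\veps\jy\leq2Q^{-10}$. We write $g=O_Q(\lambda)$, where the weight $\lambda$ may depend on $t$ and $y$, if the bounds defining $O(\lambda)$ hold with the derivatives
\[
Q^{-1}\d_t\,,\qquad\d_s\,,\qquad\jy\,\d_y
\]
in place of the usual ones. We call a function $\s(t,s,y)$ \emph{admissible} if
\[
\s=\s^0+O_Q(\veps Q^3\,\Xi)\,,\qquad\mbox{ and }\qquad\s=s\quad\mbox{ when }y=0\mbox{ or }|s|\geq a_3\,.
\]

\paragraph*{The associated rearrangement.}
Let $\s$ be admissible. By \eqref{eq:sigma0}, $1/\s_s=O_Q(1)$. So we can use $(\s,y)$ as coordinates, writing $s=\mathsf s(t,\s,y)$, and this change of variables preserves $O_Q$ estimates.
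Let $\mc I$ be the following integration at fixed $\s$:
\[
\mc Ig:=\int_0^yg\big(t,\mathsf s(t,\s,y'),y'\big)\;\mathsf s_\s(t,\s,y')\,\dd y'\,,\qquad\mbox{ and }\qquad\nu:=\mc I1\,.
\]
For $j\geq0$, the operator $\mc I$ sends $O_Q(\lambda(t)\jy^j)$ to $O_Q(\lambda(t)\jy^{j+1})$. The extra factor $\jy$ is not needed if $g$ is supported in $|y|\leq\overline a$.
Since $\nu-y=\mc I(1-\s_s)$ and $\mu Q^3\leq1$, we get
\begin{equation} \label{eq:nu}
\nu-y=O_Q(\Xi)\,.
\end{equation}

By construction, the map $(s,y)\mapsto(\s,\nu)$ has Jacobian $1$. In the new motion, the particle with labels $(s,\veps y)$ will be located at
\begin{equation} \label{eq:new}
Z(t,\s,n)+\veps D(t)\,,\qquad\mbox{ where from now on }\quad n:=\veps\nu\,.
\end{equation}
Thus $(t,\s,n)$ are Eulerian coordinates. The corresponding derivatives are
\begin{equation} \label{eq:euler-der}
\d_\s=\nu_y\d_s-\nu_s\d_y\,,\qquad\d_n=\veps^{-1}(\s_s\d_y-\s_y\d_s)\,,\qquad\d_t-\s_t\d_\s-n_t\d_n\,.
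\end{equation}
In $O_Q$ estimates, they cost the factors $1$, $1/\mu$ and $Q$ respectively.

\paragraph*{The residual.}
At the point \eqref{eq:new}, the difference between the new force and the force of the background is
\[
W:=\frac1{b(s)}\Big(\frac{\dd^2}{\dd t^2}\big[Z(t,\s,n)\big]+d\Big)-\frac1{b(\s)}\Big(Z_{tt}(t,\s,n)+d\Big)\,,\qquad d:=\veps D''\,.
\]
Let $W_1:=W\cdot Z_s(t,\s,n)$ and $W_2:=W\cdot Z_n(t,\s,n)$ be its covariant components. The pressure
\[
q_0:=-\int_0^nW_2\,\dd n'=-\,\veps\,\mc IW_2
\]
cancels the second one. Hence $W+\nabla q_0$ has components $(\mc R(\s),0)$, where
\[
\mc R(\s):=W_1-\veps\,\d_\s\mc IW_2\,.
\]

\begin{lemma} \label{l:residual}
For admissible $\s$, the residual $\mc R(\s)$ vanishes when $y=0$ or $|s|\geq a_3$. One has
\begin{equation} \label{eq:R0}
\mc R(\s^0)=O_Q(\veps Q^2\,\Xi)\,.
\end{equation}
If $\s$ and $\s+\varsigma$ are admissible and $\varsigma=O_Q(\lambda)$, where $\lambda$ is a constant multiple of $\Xi\,\jy^j$ with $j\geq0$, then
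\begin{equation} \label{eq:dR}
\mc R(\s+\varsigma)-\mc R(\s)=\frac1{b(s)}\,\mc B'(\s^0)\,\varsigma+O_Q(Q^7\mu\,\lambda)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi=\s-s$. Expanding the time derivatives, we see that $W_1$ and $W_2$ are fixed $O(1)$ functions of $(t,s,n,d)$ and of $(\xi,\xi_t,\xi_{tt},n_t,n_{tt})$.
They vanish when the last five arguments do. Moreover, $W_1=\mc B(\s)/b(s)$ when $n=n_t=n_{tt}=0$ and $d=0$. By the Taylor formula, it follows that
\[
\mc E:=W_1-\mc B(\s)/b(s)
\]
is a linear combination, with $O(1)$ coefficients, of $n_t$, of $n_{tt}$, and of the products of $n$ or $d$ with $\xi$, $\xi_t$ or $\xi_{tt}$.
By \eqref{eq:param}, \eqref{eq:sigma0} and \eqref{eq:nu}, we have
\[
\xi,\ \xi_t,\ \xi_{tt}=O_Q(\Xi)\,,\qquad n=O_Q(\mu)\,,\qquad n_t,\ n_{tt}=O_Q(\veps Q^2\,\Xi)\,,\qquad d=O_Q(\veps Q^2)\,.
\]

For $|s|\geq a_3$, we have $\s=s$ and $\nu=y$, so $W=0$ along the whole line of integration. On $y=0$, both $W$ and $\mc IW_2$ vanish, and $\d_\s$ is tangent to this line. This proves the first assertion.

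For $\s=\s^0$, we have $W_1=\mc E=O_Q(\veps Q^2\,\Xi)$. Furthermore, $W_2=O_Q(\Xi)$ everywhere, and $W_2=O_Q(\veps Q^2\,\Xi)$ for $|y|\geq a_6$, where $\xi=0$.
Since $\mu Q^2\leq1$, we get $\mc IW_2=O_Q(\Xi)$, whence \eqref{eq:R0}.

For \eqref{eq:dR}, we differentiate along the segment joining $\s$ to $\s+\varsigma$, and denote this derivative by a dot.
At fixed $(\s,y)$, the inverse function $\mathsf s$ has derivative $-\varsigma/\s_s$. Consequently, if $g=O_Q(1)$ and $\dot g=O_Q(Q^i\lambda)$ with $i\geq0$, the derivative of $\mc Ig$ is $O_Q(Q^i\jy\lambda)$.
In particular,
\[
\dot\nu=O_Q(\jy\lambda)\,,\qquad\dot n,\ \dot n_t,\ \dot n_{tt}=O_Q(Q^2\mu\lambda)\,,\qquad\dot W_2=O_Q(Q^2\lambda)\,.
\]
Using \eqref{eq:euler-der}, we see that the derivative of $\veps\,\d_\s\mc IW_2$ is $O_Q(Q^2\mu\lambda)$. The structure of $\mc E$ gives $\dot{\mc E}=O_Q(Q^4\mu\lambda)$.
Finally, along the segment, the coefficients of the second-order operator $\mc B'$ differ from those of $\mc B'(\s^0)$ by $O_Q(\veps Q^5)$. This produces an error $O_Q(\veps Q^7\lambda)$, and \eqref{eq:dR} follows.
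\end{proof}

We now define $\s^{j+1}:=\s^j+\varsigma^j$, where, for each $(s,y)$,
\begin{equation} \label{eq:corr}
\mc B'(\s^0)\,\varsigma^j=-\,b(s)\,\mc R(\s^j)\,,\qquad(\varsigma^j/\Xi)_t(-K)=0\,,\quad\varsigma^j(0)=0\,.
\end{equation}
By \eqref{eq:bead3}, Lemma \ref{l:green} applies to $\varsigma^j/\Xi$, and it costs a factor $\de^{-2}\leq Q$. By uniqueness, $\varsigma^j$ vanishes when $y=0$ or $|s|\geq a_3$.
Since $Q^8\mu\leq1$, Lemma \ref{l:residual} and an induction show that $\s^1,\dots,\s^k$ are admissible and that
\begin{equation} \label{eq:iter}
\mc R(\s^j)=O_Q\big(\veps Q^2\,\Xi\,(Q^8\mu)^j\big)\,,\qquad\varsigma^j=O_Q\big(\veps Q^3\,\Xi\,(Q^8\mu)^j\big)\,.
\end{equation}
We take $\s:=\s^k$ for the rest of the proof.

\subsection{Localisation and estimate of the force} \label{ss:force}

The map $(\s,\nu)\mapsto(s,y)$ has the generating function
\[
\psi(t,\s,y):=\int_0^y\big(\mathsf s(t,\s,y')-\s\big)\,\dd y'=O_Q(\Xi)\,,
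\]
which vanishes for $|\s|\geq a_3$. Let $\chi_3$ be a cut-off supported in $]-1,1[$ and equal to $1$ on $[-\frac12,\frac12]$.
Let $\chi_4$ be a cut-off which vanishes for $t\leq-K+\frac12$ and equals $1$ for $t\geq-K+1$. We replace $\psi$ by
\[
\widetilde\psi:=\chi_4(t)\,\chi_3(\veps y/n_0)\,\psi\,.
\]
Wherever a cut-off differs from $1$, the derivative $\d_\s\d_y\widetilde\psi=O_Q(\Xi/\jy)$ is small.
So $\widetilde\psi$ generates an area-preserving diffeomorphism of the strip, equal to the identity near its boundary and for $t\leq-K+\frac12$.

Formula \eqref{eq:new} now defines the motion $\Psi^+$, which agrees with the background outside the strip. We compute $W$ and $q_0$ for this motion and set $q:=\chi_3(n/n_0)\,q_0$.
Property (b) is clear. We estimate $W+\nabla q$ in $\mc C^k$, with respect to $(t,\s,n)$, in three regions.

\begin{itemize}
\item \emph{The region $t\geq-K+1$, $|n|\leq n_0/4$.} No cut-off is active, so the components are $(\mc R(\s^k),0)$.
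Each of the derivatives \eqref{eq:euler-der} costs at most $1/\mu$. By \eqref{eq:iter}, the $\mc C^k$ norm is at most $C|\log\de|^C\veps Q^{8k+2}$.

\item \emph{The region $t\geq-K+1$, $|n|\geq n_0/4$.} On the support, $\jy$ is comparable to $n_0/\veps$. Hence $\xi=-\d_y\widetilde\psi=O_Q(\veps Q^{10})$, while $n_t$ and $n_{tt}$ are $O_Q(\veps Q^2)$.
It follows that $W=O_Q(\veps Q^{12})$.
In the previous region, $W_2$ is $O_Q(1)$ for $|y|\leq\overline a$ and $O_Q(\veps Q^5)$ for $|y|\geq a_6$, so that region contributes $O_Q(\veps)$ to the integral defining $q_0$. Thus $q=O_Q(\veps Q^{12})$ as well.
Each derivative costs at most $CQ^{10}$, and the $\mc C^k$ norm is at most $C|\log\de|^C\veps Q^{10k+22}$.

\item \emph{The region $t\leq-K+1$.} Here $W$ and $q$ are $O_Q(Q^2\,\Xi)$, and $\Xi\leq e^{-c/(2\de)}$ by Lemma \ref{l:m}(iii).
Each derivative costs at most $1/\veps$, which is bounded by a power of $1/\de$ depending only on $k$. So the $\mc C^k$ norm is at most $\veps$.
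\end{itemize}

The derivatives of $Z+\veps D$ up to order $k+1$ are bounded by powers of $|\log\de|$, so we may pass to Cartesian coordinates.
Adding the cost of the shaking, we find that the total change of force has $\mc C^k$ norm at most $\veps Q^{10k+23}$.
By \eqref{eq:units} and \eqref{eq:param}, this is at most $C\de_+^{38}$ in the original variables.

In the patch, all the rescaled velocities are bounded by $C|\log\de|^C$. The physical velocity therefore changes by at most $C|\log\de|^Ch/\tau\leq\de^9$.
Together with Subsection \ref{ss:smooth}, this proves (c).

\subsection{End of the argument: the new layer} \label{ss:end}

It remains to prove (a). For $(\alpha,\beta)\in P_{a_8}$, let $\mf e_+(\alpha,\beta)$ be the initial position of the particle with labels $(s,\veps y)$, where
\begin{equation} \label{eq:labels}
s=\beta\,,\qquad y=\beta-\veps z\,,\qquad z:=\ell^{-2}\big(\alpha-\ell c_*\beta\big)\,.
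\end{equation}
This particle lies in the interior of $\mc P$ and has density $1/b(\beta)$. Moreover, $|\det D\mf e_+|=h^2\veps^2\ell^{-2}=h_+^2$.

We follow these particles for $t\in[0,\Delta]$, that is, for $t_+\in[-K_+-2,1]$. The cut-offs $\chi_3$ and $\chi_4$ equal $1$ there, and so does $\Xi$.
Since $\d_{t_+}=Q^{-1}\d_t$, a bound $O_Q(\lambda)$ gives a bound in $\mc C^{r+1}$ with respect to $(t_+,\alpha,\beta)$. We use the symbol $O_Q$ in the latter sense below.
We will use several times that
\begin{equation} \label{eq:slow}
g=O(\lambda)\qquad\Longrightarrow\qquad g-g_{|t=0}=O_Q(\Delta\lambda)\,,
\end{equation}
which holds because $Q^{-1}\leq\Delta$.

\paragraph*{The leading order.}
By \eqref{eq:p}, we have $\s^0=s+\vphi(t;s,-s+\veps z)$. By \eqref{eq:stopped} and the Taylor formula, $\s^0/\veps$ is an $O(1)$ function of $(t,s,z)$. It equals $z$ at $t=0$, so
\[
\s^0/\veps=z+O_Q(\Delta)\,.
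\]
This is the only place where Lemma \ref{l:tuning} is used.

At time $0$, for $|\s|\leq\eta/2$ and $|y'|\leq a_7$, relation \eqref{eq:p} gives $\mathsf s(0,\s,y')=\s+y'$. Hence the function $\nu$ associated with $\s^0$ equals $y$ at $t=0$.
The correctors change it by $O_Q(\veps Q^3)$, so
\begin{equation} \label{eq:nu-final}
\nu=\beta+O_Q(\Delta)\,.
\end{equation}

\paragraph*{The correctors.}
The vector $W$ depends on $d$ only through the term $\xi\,d/\big(b(s)b(\s)\big)$. Therefore, for $|y|\leq\overline a$ and $t\in[-K,\Delta]$,
\[
b(s)\,\mc R(\s^0)=O(\veps\,\Xi)+\veps\,\frac{\s^0-s}{b(\s^0)}\;D''\cdot\Gamma_\s(t,\s^0)+O_Q(\veps^2Q^2\,\Xi)\,.
\]
The first term is the value for $D=0$, whose estimate involves ordinary time derivatives. We solve \eqref{eq:corr} for the three terms separately.

The first term contributes $O(\veps\de^{-2})$ to $\varsigma^0$. This contribution vanishes at $t=0$, so it is $O_Q(\veps\de^{-2}\Delta)$ on $[0,\Delta]$, by \eqref{eq:slow}.
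The third term contributes $O_Q(\veps^2Q^3)$.

The contribution of the second term vanishes for $t\leq0$, by Lemma \ref{l:green}. On $[0,\Delta]$, we have $\mc B'(\s^0)=|\Gamma_\s|^2\d_t^2+O(1)\,\d_t+O(1)$. So the function
\[
\varsigma^\sharp:=-\,\veps\,\frac{\s^0-s}{b(\s^0)}\;\frac{D\cdot\Gamma_\s(t,\s^0)}{|\Gamma_\s(t,\s^0)|^2}
\]
has the right Cauchy data at $t=0$, and it solves the equation up to an error $O_Q(\veps Q)$. Integrating twice over $[0,\Delta]$, we see that this contribution is $\varsigma^\sharp+O_Q(\veps Q\Delta^2)$.
For the particles \eqref{eq:labels}, we have $\s^0=O(\veps)$ and $\Gamma_\s=\ell A_1+O_Q(\Delta)$. Hence
\[
\varsigma^\sharp=\veps\,\ell^{-2}\,\beta\,m_+(t_+)+O_Q(\veps\Delta)\,.
\]

The remaining correctors are $O_Q(\veps^2Q^{11})$, by \eqref{eq:iter}. In view of \eqref{eq:param}, we conclude that
\begin{equation} \label{eq:sigma-final}
\ell^2\,\s/\veps=\alpha-\ell c_*\beta+\beta\,m_+(t_+)+O_Q(\de_+^{17})\,.
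\end{equation}

\paragraph*{The new frame.}
For $t\geq0$, the point $Z(t,0,0)=M(t,0,0)$ moves with constant velocity. We take it as the origin of the new frame, with axes $(A_1,A_2)$ and rescaled length unit $\veps/\ell=h_+/h$.
This frame has the form \eqref{eq:frame}, with $|V_+|\leq|V|+Ch/\tau\leq1-\de_+$. In it, the position of the particle $(\alpha,\beta)$ is
\[
Y_+=\frac\ell\veps\,\Big(Z(t,\s,\veps\nu)-Z(t,0,0)+\veps D\Big)\,.
\]
By the Taylor formula, \eqref{eq:basis} and \eqref{eq:slow}, its coordinates in the basis $(A_1,A_2)$ are
\[
Y_+=\Big(\ell^2\s/\veps+\ell c_*\nu+b_*m_+(t_+)\,,\ \nu\Big)+O_Q(\Delta)\,.
\]
Inserting \eqref{eq:nu-final} and \eqref{eq:sigma-final}, we obtain
\[
Y_+=\big(\alpha+m_+(t_+)\,b(\beta)\,,\ \beta\big)+O_Q(\de_+^{17})\,.
\]
Thus $\|Y_+-M_+\|_{\mc C^{r+1}}\leq\de_+^{10}$ for small $\de$.

Finally, the central particle has $s=y=0$, so $\s=\nu=0$ for it. This gives exactly $Y_+(t_+,0,0)=\big(b_*m_+(t_+),0\big)=M_+(t_+,0,0)$.
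Property (a) follows, and the proofs of Proposition \ref{p:step} and Theorem \ref{th:main} are complete. \qed

\addcontentsline{toc}{section}{References}
{\small
\begin{thebibliography}{xxx}

\bibitem{ACM} G. Alberti, G. Crippa, A. L. Mazzucato:
{\it Exponential self-similar mixing by incompressible flows}.
J. Amer. Math. Soc., {\bf 32} (2019), 445-490.

\bibitem{AB} L. Alp\"oge, T. Buckmaster:
{\it Blowup for the Boussinesq equations with smooth forcing}.
Preprint (2026).

\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu:
{\it Finite-time singularity formation for the three-dimensional Euler equations}.
Preprint (2026), \texttt{arXiv:2611.26772}.

\bibitem{BLS} H. Bae, W. Lee, J. Shin:
{\it A blow-up criterion for the inhomogeneous incompressible Euler equations}.
Nonlinear Anal., {\bf 196} (2020), 111774.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin:
{\it ``Fourier analysis and nonlinear partial differential equations''}.
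Springer, Heidelberg, 2011.

\bibitem{BDL} E. Bru\`e, C. De Lellis:
{\it Anomalous dissipation for the forced 3D Navier-Stokes equations}.
Comm. Math. Phys., {\bf 400} (2023), 1507-1533.

\bibitem{CMT} P. Constantin, A. J. Majda, E. Tabak:
{\it Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar}.
Nonlinearity, {\bf 7} (1994), 1495-1533.

\bibitem{CF} D. C\'ordoba, C. Fefferman:
{\it Scalars convected by a two-dimensional incompressible flow}.
Comm. Pure Appl. Math., {\bf 55} (2002), 255-260.

\bibitem{CLM1} D. C\'ordoba, A. La\'in-Sanclemente, L. Mart\'inez-Zoroa:
{\it Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\veps}\cap L^2$ force}.
Preprint (2025), \texttt{arXiv:2505.20988}.

\bibitem{CLM2} D. C\'ordoba, A. La\'in-Sanclemente, L. Mart\'inez-Zoroa:
{\it Vorticity blow-up for the 2D incompressible non-homogeneous Euler equations with uniform $C^{1,\sqrt{4/3}-1-\veps}$ force}.
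Preprint (2026), \texttt{arXiv:2605.29866}.

\bibitem{CM} D. C\'ordoba, L. Mart\'inez-Zoroa:
{\it Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source}.
Preprint (2024), \texttt{arXiv:2410.22920}.

\bibitem{D1} R. Danchin:
{\it On the well-posedness of the incompressible density-dependent Euler equations in the $L^p$ framework}.
J. Differential Equations, {\bf 248} (2010), 2130-2170.

\bibitem{DF} R. Danchin, F. Fanelli:
{\it The well-posedness issue for the density-dependent Euler equations in endpoint Besov spaces}.
J. Math. Pures Appl. (9), {\bf 96} (2011), 253-278.

\bibitem{DLSY} Deng, Luo, Shao, Yin:
{\it Finite-time blow-up of smooth solutions to the two-dimensional inhomogeneous incompressible Euler equations}.
Preprint (2026), \texttt{arXiv:2612.20340}.

\bibitem{F} F. Fanelli:
{\it Geometric blow-up criteria for the non-homogeneous incompressible Euler equations in 2-D}.
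Preprint (2025), \texttt{arXiv:2502.10024}.

\bibitem{HB} B. J. Hoskins, F. P. Bretherton:
{\it Atmospheric frontogenesis models: mathematical formulation and solution}.
J. Atmos. Sci., {\bf 29} (1972), 11-37.

\bibitem{Kato} T. Kato:
{\it On classical solutions of the two-dimensional non-stationary Euler equation}.
Arch. Rational Mech. Anal., {\bf 25} (1967), 188-200.

\bibitem{Lions} P.-L. Lions:
{\it ``Mathematical topics in fluid mechanics. Vol. 1: Incompressible models''}.
Oxford University Press, New York, 1996.

\bibitem{Nash} J. Nash:
{\it The imbedding problem for Riemannian manifolds}.
Ann. of Math. (2), {\bf 63} (1956), 20-63.

\bibitem{Seeley} R. T. Seeley:
{\it Extension of $C^\infty$ functions defined in a half space}.
Proc. Amer. Math. Soc., {\bf 15} (1964), 625-626.

\bibitem{vDS} L. L. van Dommelen, S. F. Shen:
{\it The spontaneous generation of the singularity in a separating laminar boundary layer}.
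J. Comput. Phys., {\bf 38} (1980), 125-140.

\bibitem{Wol} W. Wolibner:
{\it Un th\'eor\`eme sur l'existence du mouvement plan d'un fluide parfait, homog\`ene, incompressible, pendant un temps infiniment long}.
Math. Z., {\bf 37} (1933), 698-726.

\bibitem{Zheng} F. Zheng:
{\it Finite-time blowup of the Euler equation without forcing}.
Expository notes (2026), \texttt{arXiv:2610.02509}.

\end{thebibliography}
}
\end{document}
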